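\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\hor}{\operatorname{hor}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}.}
\newcommand{\pf}{\smallskip\noindent{\it Proof}. }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\Large\bf The sharp symplectic Parshin--Arakelov inequality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{\S1. Introduction}

Lefschetz fibrations tie symplectic four-manifolds to mapping class groups and to the moduli space of stable curves. It is natural to ask how much of the numerical theory of holomorphic fibrations remains true for them.

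For a relatively minimal holomorphic fibration with fiber genus $g\ge2$ and base genus $h$, the Parshin--Arakelov inequality reads $c_1^2\ge 8(g-1)(h-1)$. Using Seiberg--Witten theory, T.-J. Li [Li] proved the same inequality with $2$ in place of $8$ for relatively minimal Lefschetz fibrations that are neither rational nor ruled. He showed that his bound is sharp for $h=0$, and left the case of positive $h$ open. In this paper we find the best constant.

\stm{Theorem 1} {\it Every relatively minimal Lefschetz fibration $M$ with fiber genus $g\ge1$ and base genus $h\ge1$ satisfies
$$c_1^2(M)\ \ge\ \frac{14}{3}\,(g-1)(h-1).$$
The constant is optimal for each $h\ge2$: given $\epsilon>0$, for all sufficiently large $g$ there is such a fibration, with exactly one singular fiber, for which $c_1^2(M)<(\frac{14}3+\epsilon)(g-1)(h-1)$.}

\medskip
We allow the critical set to be empty. Since $c_1^2=2e+3\sigma$, where $e$ is the Euler number and $\sigma$ the signature, the inequality then takes the following form.

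\stm{Theorem 2} {\it Every oriented surface bundle $M$ with fiber genus $g\ge1$ and base genus $h\ge1$ satisfies
$$|\sigma(M)|\ \le\ \frac5{18}\,e(M).$$
For each $h\ge2$, the maximum of $\sigma/e$ over these bundles tends to $5/18$ as $g\to\infty$.}

\medskip
Kotschick [Ko1] proved this bound with the constant $1/2$. A preprint of Hamenst\"adt [H] gives $1/3$, which corresponds to the constant $4$ in Theorem 1 when there are no singular fibers. The largest ratio $\sigma/e$ we know of in earlier examples is $2/9$, due to Catanese and Rollenske [CR].

Our argument also bounds $c_1^2$ from above, and this is of interest for holomorphic fibrations.

\stm{Theorem 3} {\it A non-isotrivial semistable holomorphic fibration $M\to\Sigma$ with fiber genus $g\ge3$, base genus $h$ and $s$ singular fibers satisfies
$$K_{M/\Sigma}^2\ \le\ \frac56\,(2g-2)(2h-2+s),$$
and equality occurs for every $g\ge3$. In particular, a Kodaira fibration has $c_1^2\le\frac{17}6c_2$.}

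\medskip
With $1$ in place of $5/6$ this is Vojta's canonical class inequality [Vo]. LeBrun asked whether $c_1^2/c_2$ is bounded away from $3$ for Kodaira fibrations. Lin [Lin] and Ho and Yeung [HY] recently showed that it is, with explicit gaps smaller than $10^{-6}$, and [HY] improves Vojta's constant by a similar amount.

The proof of the inequalities uses no gauge theory. From the discriminant of a quadratic differential we build an integer index for pairs of measured foliations, modeled on the Maslov index (see [BG]). The main point is that this index is monotone when a quadratic differential is rotated. Monotonicity bounds the associated cocycle, and it also shows that every singular fiber contributes with a favorable sign. The classical argument of Milnor [Mi] and Wood [Wo] then applies. Zeros of abelian differentials were used to study the signature, in a different way, in [H].

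In \S2 we collect what we need about fibrations and quadratic differentials. In \S3 we construct the index and prove the three inequalities. In \S4 we prove that they are sharp, starting from Teichm\"uller curves, and give an application to the Hodge bundle.

\section*{\S2. Lefschetz fibrations and quadratic differentials}

Unless otherwise stated, $F$ is a closed oriented surface of genus $g\ge3$, with mapping class group $\Gamma$ and Teichm\"uller space $\T$. We put
$$N=10(g-1).$$

\stm{Definition 2.1} Let $\Sigma$ be a closed connected oriented surface of genus $h$. A {\it stable family} over $\Sigma$ is the pull-back of the universal curve by a smooth map from $\Sigma$ to the stack $\overline{\mathcal M}_g$. We require that only finitely many points go to the boundary, and that the map be holomorphic in an oriented chart about each of them. We write $s$ for the number of these points and $\Sigma^\circ$ for their complement. We write $\kappa$ for the value on $[\Sigma]$ of $\kappa_1=\pi_*(c_1(\omega)^2)$, where $\pi$ is the projection and $\omega$ the relative dualizing sheaf.

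\medskip
A surface bundle or a relatively minimal Lefschetz fibration becomes a stable family after a choice of complex structures on the fibers (see [Sm]). A semistable holomorphic fibration gives one by passing to its stable model. In each case $K_M=\omega\otimes\pi^*K_\Sigma$, so
$$c_1^2(M)=2e(M)+3\sigma(M)=\kappa+8(g-1)(h-1).\eqno(2.1)$$
In the holomorphic case $\kappa=K_{M/\Sigma}^2$, and for a surface bundle $\kappa=3\sigma$.

The monodromy is the homomorphism $\pi_1(\Sigma^\circ)\to\Gamma$ for which the classifying map from the universal cover of $\Sigma^\circ$ to $\T$ is equivariant. Suppose that the nodes of a singular fiber have vanishing cycles $\gamma_j$ and local equations $\xi\eta=u^{k_j}$. Then a counterclockwise loop about $u=0$ has monodromy $\prod T_{\gamma_j}^{k_j}$. This fixes our convention for the direction of the Dehn twist $T_\gamma$. We call such a product a {\it positive multitwist}.

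We now recall the discriminant. Let $\LL=\langle\omega^2,\omega^3\rangle$ be the Deligne pairing [ACG, XIII.5]. It is a line bundle on $\overline{\mathcal M}_g$ with $c_1(\LL)=6\kappa_1$. It is generated by symbols $\langle l,m\rangle$, where $l$ and $m$ are meromorphic sections of $\omega^2$ and $\omega^3$ whose divisors are disjoint and avoid the nodes. The relations are
$$\langle fl,m\rangle=f(\operatorname{div}m)\langle l,m\rangle,\qquad \langle l,fm\rangle=f(\operatorname{div}l)\langle l,m\rangle .$$
Let $q$ be a holomorphic section of $\omega^2$ on a stable curve, with finitely many zeros and none at a node. At each zero its derivative $dq$ is a well-defined element of $\omega^3$. Counting zeros with multiplicity, put
$$\Delta(q)=\langle q,m\rangle\prod_{q(x)=0}\frac{dq}{m}(x)\ \in\ \LL .$$
By the second relation this is independent of $m$. It is natural under isomorphisms, holomorphic in families, and zero exactly when $q$ has a multiple zero. Since $\omega^3$ has degree $6g-6$ and $q$ has $4g-4$ zeros, the first relation gives
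$$\Delta(cq)=c^N\Delta(q)\qquad(c\in\mathbb C^*).\eqno(2.2)$$
The class of the divisor $\Delta=0$ was computed by Korotkin and Zograf [KZ].

Fix a trivialization of $\LL$ over $\T$. Then $\frac1{2\pi}\arg$ identifies the bundle of rays in $\LL$ with $\T\times\mathbb R/\mathbb Z$, and $\Gamma$ acts on this bundle. Let $\widetilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to $\T\times\mathbb R$. Its elements map fibers to fibers by translations. It is a central extension of $\Gamma$, with kernel generated by $\zeta:(X,\theta)\mapsto(X,\theta+1)$.

Multitwists have preferred lifts. Let $A\subset\Gamma$ be generated by the twists about the components of a multicurve. Add to $\T/A$ the stable curves obtained by pinching some of these components. The result is the Bers deformation space, a complex manifold carrying a universal family of marked stable curves (see [HK]). Fenchel--Nielsen coordinates show that it is a cell. Thus $\LL$ has a nowhere zero section on it, unique up to homotopy. The continuous arguments of this section are graphs in $\T\times\mathbb R$, and each $T\in A$ has a unique lift $\widetilde T$ preserving each of these graphs. The map $T\mapsto\widetilde T$ is a homomorphism on $A$, compatible with conjugation and with passing to a smaller multicurve. Any two nowhere zero sections of a line bundle over a disc are homotopic, so we have the following property.

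\smallskip
\noindent$(*)$ Consider a holomorphic family over a disc, singular only at the center and with monodromy $T$, and a section of $\LL$ with no zero on the disc. Along a counterclockwise loop about the center, the section lifts to a path in $\T\times\mathbb R$ whose endpoint is the image of its starting point under $\widetilde T$.

\stm{Lemma 2.2} {\it Let a stable family have monodromies $A_j,B_j,T_j$ along standard generators of $\pi_1(\Sigma^\circ)$, where $T_1,\dots,T_s$ are the local monodromies. For any lifts $\widetilde A_j,\widetilde B_j$,
$$\prod_{j=1}^h[\widetilde A_j,\widetilde B_j]=\zeta^{6\kappa}\,\widetilde T_1\cdots\widetilde T_s .$$}

\pf Choose a section of $\LL$ over $\Sigma$ with a single zero $x_0\in\Sigma^\circ$. Its index is $6\kappa$. The section lifts to a map from the universal cover of $\Sigma^\circ\setminus\{x_0\}$ to $\T\times\mathbb R$, which is equivariant for a homomorphism to $\widetilde\Gamma$. This homomorphism sends the counterclockwise loop about $x_0$ to $\zeta^{6\kappa}$. By $(*)$ it sends the loops about the singular values to the $\widetilde T_j$. The product of these $s+1$ loops is the product of the $h$ commutators, and commutators do not depend on the choice of lifts.\done

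Let $\Q$ be the space of nonzero holomorphic quadratic differentials, with projection $p:\Q\to\T$. Let $\D\subset\Q$ be the zero set of $\Delta$, and let $\PP=\Q\setminus\D$ be the principal stratum.

\stm{Example 2.3} Let $q\in\PP$, and write $\sqrt q=dx+i\,dy$ locally. For $\tau$ in the upper half-plane $\mathbb H$ put
$$q^\tau=-(dy-\tau\,dx)^2 .$$
This is the Teichm\"uller disc of $q$. It is a holomorphic map $\mathbb H\to\PP$ with $q^i=q$.

Suppose that the vertical foliation of $q$ consists of cylinders with cores $\gamma_j$, circumferences $c_j$ and widths $k_jc_j$, where the $k_j$ are positive integers. On the cylinder $0\le x\le k_jc_j$ put
$$\xi=\exp\big(2\pi i(\tau x-y)/c_j\big),\qquad \eta=\exp\big(2\pi i(\tau(k_jc_j-x)+y)/c_j\big).$$
The values of $\xi$ on the side $x=0$, and of $\eta$ on the other side, do not depend on $\tau$. Moreover $\xi\eta=u^{k_j}$, where $u=e^{2\pi i\tau}$. So the surfaces $p(q^\tau)$ form a plumbing family over the disc $|u|<1$, with monodromy $T=\prod T_{\gamma_j}^{k_j}$, and $q^{\tau+1}=Tq^\tau$. On the cylinder we have $q^\tau=(c_j/2\pi)^2(d\xi/\xi)^2$. Hence $q^\tau$ extends over $u=0$ as a section of $\omega^2$ with simple zeros, none at a node. In particular $\Delta(q^\tau)$ is a section of $\LL$ with no zero on the whole disc.

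\medskip
Let $\MF$ be the space of nonzero measured foliations up to isotopy and Whitehead moves, and let $\iota$ be the intersection number. Let $\hor(q)\in\MF$ be the horizontal foliation of $q$, with measure $|\im\sqrt q|$. We use four standard facts.

\smallskip
\noindent(A) The map $(p,\hor):\Q\to\T\times\MF$ is a homeomorphism [HM]. We write $q_\lambda(X)$ for the preimage of $(X,\lambda)$, and put
$$\delta(X,\lambda)=\Delta(q_\lambda(X))\in\mathbb C .$$

\noindent(B) The map $q\mapsto(\hor(q),\hor(-q))$ is a homeomorphism from $\Q$ onto the open set of filling pairs in $\MF\times\MF$ [GM]. We write $q(\lambda,\nu)$ for its inverse.

\smallskip
\noindent(C) Each stratum has local period coordinates [Ve]. The periods $\pm\int\sqrt q$ of saddle connections are rational linear forms in these coordinates, and they span the space of all such forms. A stratum with $k$ distinct zeros has complex dimension $2g-1+k$ if it consists of squares of abelian differentials, and $2g-2+k$ otherwise. In $\PP$, the fibers of $\hor$ are locally the level sets of the imaginary parts of the coordinates.

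\smallskip
\noindent(D) For every $q$ and almost every $t\in\mathbb R$, the horizontal foliation of $e^{2\pi it}q$ has no saddle connection and is uniquely ergodic [KMS]. A foliation with these two properties has zero intersection only with its own multiples [R], so it fills with every foliation not proportional to it.

\stm{Definition 2.4} A foliation is {\it generic} if it is uniquely ergodic, has no saddle connection, and has only three-pronged singularities. A class in $\MF$ is a {\it wall} if it has a representative with no saddle connection, one four-pronged singularity, and all other singularities three-pronged.

\medskip
A generic foliation admits no Whitehead move, so it does not lie in $\hor(\D)$. By (D), $\hor(q)$ is generic for almost every $q\in\PP$. Generic foliations are therefore dense, and they form uncountably many projective classes.

For a wall $\lambda$, the only possible Whitehead moves split the four-pronged singularity or undo the splitting. So a differential with horizontal foliation $\lambda$ is of one of two kinds. Either it has one double zero, simple zeros otherwise, and no horizontal saddle connection; or it lies in $\PP$ and has exactly one horizontal saddle connection, which joins two distinct zeros.

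\stm{Lemma 2.5} {\it For almost every $q\in\PP$, each of the foliations $\hor(e^{2\pi it}q)$, $t\in\mathbb R$, is a wall or lies outside $\hor(\D)$.}

\pf For $q\in\Q$, let $\operatorname{rk}(q)$ be the dimension of the $\mathbb Q$-span of the imaginary parts of the periods of saddle connections. Consider the tree dual to the horizontal foliation in the universal cover of $F$. Its branch points are the images of the zeros. The distance between two of them is the total height of the flat geodesic joining the zeros, which is a chain of saddle connections. So the span in question is also the span of the distances between branch points. Thus $\operatorname{rk}(q)$ depends only on $\hor(q)$.

If $q'$ lies in a stratum of dimension $d$, then $\operatorname{rk}(q')\le d$ by (C). If $q'$ has a horizontal saddle connection, then $\operatorname{rk}(q')\le d-1$. The stratum with one double zero and all other zeros simple has dimension $6g-7$. Every other stratum in $\D$ has dimension at most $6g-8$; for squares this is because $4g-3\le6g-8$ when $g\ge3$. Hence $\hor(q')$ is a wall whenever $q'\in\D$ and $\operatorname{rk}(q')\ge6g-7$.

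Now suppose that $q\in\PP$ and $\operatorname{rk}(e^{2\pi it}q)\le6g-8$ for some $t$. Since $\dim\PP=6g-6$, two independent rational linear forms $z,z'$ in the periods are both real at $e^{2\pi it}q$. Then $\im(z\overline{z'})=0$ at $q$. These equations define countably many null sets.\done

\stm{Lemma 2.6} {\it Let $\lambda$ be a wall, and let $X_r$, $0\le r\le1$, be a path in $\T$ with $q_\lambda(X_0)\in\PP$. There are a neighborhood $W$ of $\lambda$ and continuous functions $Z,R:[0,1]\times W\to\mathbb C$ such that

\noindent 1. $\delta(X_r,\mu)=Z(r,\mu)R(r,\mu)$, and $R$ has no zero;

\noindent 2. $\im Z(r,\mu)$ does not depend on $r$;

\noindent 3. $Z(0,\lambda)>0$, and $Z(0,\mu)$ is the period in $q_\mu(X_0)$ of the continuation of the horizontal saddle connection of $q_\lambda(X_0)$.}

\pf We first work near one differential $q=q_\lambda(X)$. Let $K(q)$ be its double zero or its horizontal saddle connection. Choose a small closed disc $U$ about $K(q)$ containing no other zero. For $q'$ near $q$ there are two zeros in $U$, counted with multiplicity, so $\sqrt{q'}$ is single-valued along $\partial U$. After a choice of sign we obtain a holomorphic function
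$$z(q')=\frac12\int_{\partial U}\sqrt{q'} .$$
It has three properties.

(i) {\it The two zeros in $U$ either coincide, and then $z=0$, or are joined in $U$ by a saddle connection of period $\pm z$.} If $K(q)$ is a saddle connection, it persists near $q$. If $K(q)$ is a double zero, the two zeros are much closer to each other in the flat metric than to $\partial U$, so a shortest path between them is a saddle connection in $U$. In both cases we compute $z$ by shrinking $\partial U$ onto this path.

(ii) {\it $\Delta$ is $z$ times a nowhere zero holomorphic section of $\LL$.} If $K(q)$ is a saddle connection, neither $\Delta$ nor $z$ vanishes near $q$. Otherwise the Weierstrass preparation theorem gives $q'=\rho(w)((w-b)^2-a)\,dw^2$ on $U$, where $\rho,a,b$ depend holomorphically on $q'$ and $\rho$ has no zero. The definition of $\Delta$ shows that it is $a$ times a unit. So is $z$, because expanding the square root gives $z=\pm\frac{\pi i}2\,a\,(\sqrt{\rho(b)}+O(a))$.

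(iii) {\it On a small product neighborhood of $(X,\lambda)$, the number $\im z(q_\mu(X'))$ does not depend on $X'$.} For generic $\mu$ all the $q_\mu(X')$ lie in $\PP$, and the claim follows from (i) and (C). It follows for all $\mu$ by density and continuity.

Since $z(q)$ is real, (iii) shows that $z(q_\lambda(X'))$ is real for $X'$ near $X$. By (i), $K(q_\lambda(X'))$ lies in $U$. Hence the functions $z$ constructed at $q_\lambda(X)$ and at $q_\lambda(X')$ agree up to sign near the latter point.

Now divide the path into finitely many arcs, each lying in one such neighborhood, and choose the signs successively, beginning with $z(q_\lambda(X_0))>0$. For small $W$ the functions $z(q_\mu(X_r))$ fit together to a continuous function $Z$, and the units in (ii) fit together to $R$.\done

\section*{\S3. Symplectic Parshin--Arakelov inequality}

In this section we prove the inequalities in Theorems 1, 2 and 3. We begin with the index.

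\stm{Definition 3.1} A {\it lifted foliation} $\ba$ consists of the projective class of a generic foliation $\lambda$ and a continuous branch $\theta_\ba:\T\to\mathbb R$ of $\frac1{2\pi}\arg\delta(\,\cdot\,,\lambda)$. For lifts $\ba$ of $\lambda$ and $\bb$ of $\nu$, their {\it index} is
$$\Phi(\ba,\bb)=\theta_\ba(X)-\theta_\bb(X).$$
Here $X=p(q(\lambda,\nu))$ if $\lambda$ and $\nu$ are not proportional, and $X$ is arbitrary if they are.

\medskip
The branches exist because $\delta(\,\cdot\,,\lambda)$ has no zero and $\T$ is contractible. By (2.2) they are unchanged when $\lambda$ is rescaled. At $X=p(q(\lambda,\nu))$ we have $q_\nu(X)=-q_\lambda(X)$. Since $N$ is even, $\delta(X,\nu)=\delta(X,\lambda)$, so $\Phi$ is an integer. It varies continuously when $\lambda$ and $\nu$ are rescaled, so it is well defined.

The group $\widetilde\Gamma$ acts on lifted foliations through its action on the graphs of the functions $\theta_\ba$. For $G\in\widetilde\Gamma$ we have
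$$\Phi(G\ba,G\bb)=\Phi(\ba,\bb)=-\Phi(\bb,\ba),\qquad \Phi(\zeta\ba,\bb)=\Phi(\ba,\bb)+1 .$$

Let $q\in\PP$, and choose a value $\vartheta$ of $\frac1{2\pi}\arg\Delta(q)$. Put $q_t=e^{2\pi it}q$ and $\lambda_t=\hor(q_t)$. When $\lambda_t$ is generic, (2.2) allows us to define a lift $\ba_t$ of $\lambda_t$ by
$$\theta_{\ba_t}(p(q))=\vartheta+Nt .$$
Note that $\ba_{t+1}=\zeta^N\ba_t$. The next statement is the key step.

\stm{Proposition 3.2} {\it Let $\bb$ be a lift of a generic foliation $\nu$. Then $f(t)=\Phi(\ba_t,\bb)$ is nondecreasing on the set of $t$ for which $\lambda_t$ is generic and not proportional to $\nu$.}

\pf We first find a local formula for the index. Let $\hat q\in\PP$, and suppose that $\lambda=\hor(\hat q)$ is not proportional to $\nu$. Choose a path $X_r$ from $X_0=p(\hat q)$ to $X_1=p(q(\lambda,\nu))$, and a continuous branch $\hat\vartheta$ of $\frac1{2\pi}\arg\Delta$ near $\hat q$. Consider those $q'$ near $\hat q$ for which $\mu=\hor(q')$ is generic. Let $\ba(q')$ be the lift of $\mu$ taking the value $\hat\vartheta(q')$ at $p(q')$. Let $v(\mu)$ be the change of $\frac1{2\pi}\arg\delta(X_r,\mu)$ as $r$ runs from $0$ to $1$.

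The function $\delta$ is nonzero at $(X_0,\lambda)$ because $\hat q\in\PP$. It is nonzero at $(X_1,\lambda)$ because $q_\lambda(X_1)=-q_\nu(X_1)$ and $\nu$ is generic. As $q'\to\hat q$, we have $p(q')\to X_0$ and, by (B), $p(q(\mu,\nu))\to X_1$. Therefore
$$\Phi(\ba(q'),\bb)=\hat\vartheta(\hat q)-\theta_\bb(X_1)+v(\mu)+o(1)\qquad\hbox{as }q'\to\hat q.\eqno(3.1)$$
If $\lambda\notin\hor(\D)$, then $v$ is defined and continuous on a whole neighborhood of $\lambda$. In that case the integer $\Phi(\ba(q'),\bb)$ is constant for $q'$ near $\hat q$.

Now let $t_1<t_2$ be in the domain of $f$. By what we have just shown, $f(t_1)$ and $f(t_2)$ do not change under a small perturbation of $q$ that keeps $\lambda_{t_1}$ and $\lambda_{t_2}$ generic. Almost every small perturbation does so. Also, $\mathbb C^*\cdot\hor^{-1}(\nu)$ is a null set, since by (C) it is the smooth image of a manifold of real dimension $6g-4<12g-12$. So in proving $f(t_1)\le f(t_2)$ we may assume that $q$ is as in Lemma 2.5 and that no $\lambda_t$ is proportional to $\nu$.

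The domain of $f$ is dense by (D). It is therefore enough to show that $f$ is nondecreasing near each real number $t_0$. Apply (3.1) with $\hat q=q_{t_0}$ and $q'=q_t$. If $\lambda=\lambda_{t_0}$ is not in $\hor(\D)$, then $f$ is constant near $t_0$.

Otherwise $\lambda$ is a wall, and we write $\delta=ZR$ as in Lemma 2.6. The contribution of $R$ to $v(\lambda_t)$ is continuous in $t$. Since $q_{\lambda_t}(X_0)=q_t$, we have
$$Z(0,\lambda_t)=e^{\pi i(t-t_0)}Z(0,\lambda),\qquad Z(0,\lambda)>0 .$$
The imaginary part of $Z$ is independent of $r$. So the whole path $r\mapsto Z(r,\lambda_t)$ lies in the upper half-plane when $t$ is slightly larger than $t_0$, and in the lower half-plane when $t$ is slightly smaller. The number $Z(1,\lambda)$ is real, and it is nonzero because $\delta(X_1,\lambda)\ne0$.

If $Z(1,\lambda)>0$, the contribution of $Z$ to $v(\lambda_t)$ tends to $0$ from both sides. If $Z(1,\lambda)<0$, it tends to $-\frac12$ as $t\uparrow t_0$ and to $\frac12$ as $t\downarrow t_0$. By (3.1), the integer $f$ is constant on each side of $t_0$, near $t_0$, and it jumps by $0$ or $+1$.\done

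\stm{Corollary 3.3} {\it Any three lifted foliations satisfy
$$|\Phi(\ba,\ba')+\Phi(\ba',\bb)+\Phi(\bb,\ba)|\le N/2 .$$}

\pf The sum does not depend on the lifts, and it vanishes if two of the underlying foliations $\lambda,\lambda',\nu$ are proportional. Otherwise take $q=q(\lambda,\lambda')$, $\ba=\ba_0$ and $\ba'=\ba_{1/2}$. The sum is then $-N/2+f(\frac12)-f(0)$. By Proposition 3.2, $f(0)\le f(\frac12)\le f(1)=f(0)+N$.\done

\stm{Corollary 3.4} {\it Let $T$ be a positive multitwist. Let $\ba$ and $\bb$ be lifts of $\lambda$ and $\nu$, where $\nu$ is proportional to neither $\lambda$ nor $T\lambda$. Then
$$-N\le\Phi(\widetilde T\ba,\bb)-\Phi(\ba,\bb)\le0 .$$}

\pf Write $T=\prod T_{\gamma_j}^{k_j}$. Put $c_j=\iota(\lambda,\gamma_j)$ and $q=q(\lambda,\sum k_jc_j\gamma_j)$. This differential lies in $\PP$ because $\lambda$ is generic. Its vertical cylinders have circumferences $c_j$ and widths $k_jc_j$, as in Example 2.3. Choose $\vartheta$ so that $\ba_0=\ba$. We claim that $\widetilde T\ba=\ba_{-1/4}$.

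For $r,w\in[0,1]$ put
$$H(r,w)=\big((dx+rw\,dy)+i(dy-w\,dx)\big)^2 .$$
These differentials lie in $\PP$, since they come from $q$ by linear maps of determinant $1+rw^2>0$. We have $H(r,0)=q$. Lift $\Delta\circ H$ to $\T\times\mathbb R$, starting on the graph of $\theta_\ba$.

The path $H(0,w)=q^{i+w}$ covers a counterclockwise loop in the disc of Example 2.3. By $(*)$, its lift ends on the graph belonging to $\widetilde T\ba$. The path $H(1,w)=(1-iw)^2q$ consists of positive multiples of $q_t$, with $t$ running from $0$ to $-1/4$. Its lift ends on the graph belonging to $\ba_{-1/4}$. Finally, all the $H(r,1)$ have the same horizontal foliation $T\lambda$, so the two endpoints lie on the same graph. This proves the claim.

By Proposition 3.2, $f(0)-N=f(-1)\le f(-\frac14)\le f(0)$.\done

Fix a lifted foliation $\ba$, and define $\phi:\widetilde\Gamma\to\mathbb Z$ by $\phi(G)=\Phi(G\ba,\ba)$. Then $\phi(G^{-1})=-\phi(G)$ and $\phi(\zeta G)=\phi(G)+1$. Corollary 3.3, applied to $GG'\ba$, $G\ba$ and $\ba$, gives $|\phi(GG')-\phi(G)-\phi(G')|\le N/2$. Hence
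$$|\phi(C)|\le2hN\qquad\hbox{if $C$ is a product of $h$ commutators.}\eqno(3.2)$$
Next let $P=\widetilde T_1\cdots\widetilde T_s$, where the $T_j$ are positive multitwists. Choose $\bb$ whose projective class is outside the countable $\Gamma$-orbit of that of $\ba$. Applying Corollary 3.4 once for each factor gives $-sN\le\Phi(P\ba,\bb)-\Phi(\ba,\bb)\le0$. By Corollary 3.3,
$$-(s+\tfrac12)N\le\phi(P)\le\tfrac12N .\eqno(3.3)$$

\stm{Theorem 3.5} {\it A stable family of genus $g\ge3$ satisfies
\begin{align*}
\kappa&\ge-\tfrac53(g-1)(2h-2)&&\hbox{if }h\ge1,\\
\kappa&\le\tfrac53(g-1)(2h-2+s)&&\hbox{if }2h-2+s\ge0 .
\end{align*}}

\pf Lemma 2.2 has the form $C=\zeta^{6\kappa}P$, so $6\kappa=\phi(C)-\phi(P)$. By (3.2) and (3.3),
$$-(2h-2+\tfrac52)N\le6\kappa\le(2h-2+s+\tfrac52)N .$$
If $h\ge1$, pull the family back to a connected unramified cover of $\Sigma$ of degree $d$. This multiplies $\kappa$ and $2h-2$ by $d$. Letting $d\to\infty$ gives $6\kappa\ge-(2h-2)N$.

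If $2h-2+s\ge0$, take a connected cover of $\Sigma^\circ$ of degree $d$ and complete it to a branched cover of $\Sigma$. The pull-back is again a stable family, and $\kappa$ and $2h-2+s$ are multiplied by $d$. Letting $d\to\infty$ gives $6\kappa\le(2h-2+s)N$.\done

For $g\ge3$, the inequality of Theorem 1 now follows from (2.1), since $8-\frac{10}3=\frac{14}3$. For $g=1$ we have $c_1^2=0$ (see [M1]). For $g=2$, Matsumoto's formula [M2] gives $\sigma=-\frac35s_0-\frac15s_1$, where $s_0$ and $s_1$ count the irreducible and the reducible singular fibers. Thus $c_1^2=8(h-1)+(s_0+7s_1)/5$, which is more than we need.

The inequality of Theorem 2 is that of Theorem 1, applied with both orientations of the base. The inequality of Theorem 3 is the upper bound in Theorem 3.5. Indeed, $\T$ is a bounded domain, so a non-isotrivial holomorphic family has $2h-2+s>0$. A Kodaira fibration has $g\ge3$ and $s=0$, so $c_1^2=2c_2+\kappa\le\frac{17}6c_2$.

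\section*{\S4. Sharpness of the constants}

We first show that Teichm\"uller curves in $\PP$ attain the upper bound of Theorem 3.5. We then remove their singular fibers at a small cost and reverse the orientation. The value of $\kappa$ on a Teichm\"uller curve is known (see [CM], and also [EKZ]); we include the short computation.

Let $q\in\PP$ have all its periods in $\mathbb Q(i)$. Such differentials exist in every genus by (C). The derivative maps the group of orientation-preserving affine homeomorphisms of $q$, with finite kernel, onto a group commensurable with $PSL_2(\mathbb Z)$ (see [GJ]). Fix a zero $*$ of $q$, and let $\Gamma_*$ be the mapping class group of $(F,*)$. Call a subgroup $V$ of the affine group {\it admissible} if it has finite index, fixes $*$, and acts trivially on $H_1(F;\mathbb Z/3)$.

\stm{Proposition 4.1} {\it For admissible $V$, the surfaces $p(q^\tau)$ over $\Sigma^\circ=\mathbb H/V$ extend to a holomorphic stable family with $6\kappa=N(2h-2+s)$. Its monodromy lifts to $\Gamma_*$, and the local monodromies are positive multitwists in $\Gamma_*$ as well.}

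\pf The mapping classes acting trivially on $H_1(F;\mathbb Z/3)$ form a torsion-free group of pure elements [I]. So $V$ embeds in $PSL_2(\mathbb R)$ as a torsion-free lattice. The fixed direction of a parabolic element of $V$ decomposes $F$ into cylinders, and the element acts with finite order on the graph of saddle connections in that direction. By purity it fixes this graph pointwise. It is therefore a multitwist in the cylinders, relative to the zeros. After a change of flat coordinates in $SL_2(\mathbb R)$, the family near the corresponding cusp is that of Example 2.3.

Such a change of coordinates gives $dy-\tau\,dx=(c\tau+d)(dy'-\tau'dx')$, where $\tau'=(a\tau+b)/(c\tau+d)$. It leaves $q^\tau\otimes\partial_\tau$ unchanged. Hence $\Delta(q^\tau)\otimes\partial_\tau^{\otimes N}$ is $V$-invariant, and it defines a nowhere zero section of $\LL\otimes(T\Sigma^\circ)^{\otimes N}$. At a cusp, $\Delta(q^\tau)$ generates $\LL$ by Example 2.3, and $\partial_\tau=2\pi i\,u\,\partial_u$ has a simple zero. Counting zeros gives $6\kappa+N(2-2h)=Ns$.\done

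The minimal resolution of this family gives equality in Theorem 3, whose proof is now complete. Next we arrange that the local monodromies contain few twists.

\stm{Lemma 4.2} {\it For every $\epsilon>0$ there is a family as in Proposition 4.1 with the following properties.

\noindent 1. Both $g$ and $\chi=2h-2+s$ are at least $1/\epsilon$.

\noindent 2. All vanishing cycles are nonseparating.

\noindent 3. The sum $n$ of the exponents in all the local monodromies is at most $\epsilon\chi\lfloor g/3\rfloor$.}

\pf Start with such a differential $q_0$ on a surface $F_0$ of genus three and an admissible group $V_0$, with invariants $\chi_0\ge1$ and $n_0$. Choose one local monodromy for each cusp of $V_0$. Together they involve finitely many curves. Let $\ell$ be large. By residual finiteness there is a finite characteristic cover $F\to F_0$, of degree $d\ge\ell$, in whose deck group each of these curves has order at least $\ell$. The same is then true of their images under $V_0$. We may assume that the cover dominates every double cover of $F_0$.

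Every lift to $F$ of an essential simple closed curve is nonseparating. Indeed, lifts of nonseparating curves are always nonseparating, and a separating curve has nonseparating lifts in a double cover that is nontrivial on both of its sides.

Let $q$ be the pull-back of $q_0$, and choose a preimage $*$ of the marked zero. Each element of $V_0$ has a unique affine lift fixing $*$. Choose an admissible subgroup $V$ of index $k\ge1/\epsilon$ in the group of these lifts. Then $\chi=k\chi_0$.

Consider a cusp of $V$ that covers a cusp of $V_0$ with degree $w$. Let a cylinder of $q_0$ be twisted $k_j$ times at the latter cusp, and let its core have order $\ell_j\ge\ell$ in the deck group. It has $d/\ell_j$ preimages, and each is twisted $wk_j/\ell_j$ times at the cusp of $V$. The degrees $w$ over one cusp of $V_0$ add up to $k$. Therefore $n\le kdn_0/\ell^2$.

Since $g=2d+1$, we have $\lfloor g/3\rfloor\ge d/2$. So $n\le(2n_0/\ell^2)\,\chi\lfloor g/3\rfloor$, and it remains to take $\ell$ large.\done

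We need two known results. The first is due to Korkmaz and Ozbagci [KO]: {\it on a surface of genus three with one boundary component, a nonseparating Dehn twist is a product of two commutators.} To see it, embed a lantern with connected complement, boundary curves $a,b,c,d$ and interior curves $x,y,z$. The lantern relation reads $T_a=(T_xT_b^{-1}T_yT_c^{-1})(T_zT_d^{-1})$. The first factor is $[T_xT_b^{-1},f]$ for a diffeomorphism $f$ taking $(x,b)$ to $(c,y)$. The second is a commutator because $T_z$ and $T_d$ are conjugate.

The second is Bavard duality [Ba]. Let $\psi$ be a homogeneous quasimorphism on a group, with defect $D=\sup|\psi(xy)-\psi(x)-\psi(y)|$. Then $\psi$ is conjugation invariant, additive on commuting elements, and bounded by $D$ on commutators. If some power of $x$ lies in the commutator subgroup, its stable commutator length $\operatorname{scl}(x)$ is the infimum of $h/k$ over all expressions of $x^k$, $k>0$, as a product of $h$ commutators. Bavard's theorem says that $\operatorname{scl}(x)=\sup|\psi(x)|/2D$, taken over all $\psi$ with $D>0$.

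\stm{Proposition 4.3} {\it There are surface bundles with a section, with base genus at least two and arbitrarily large fiber genus, for which $\sigma/e$ is arbitrarily close to $5/18$.}

\pf Take the family of Lemma 4.2 with $\epsilon<1/6$. Let $\widetilde\Gamma_*$ be the pull-back to $\Gamma_*$ of the extension $\widetilde\Gamma$. Let $\psi$ be a homogeneous quasimorphism on $\widetilde\Gamma_*$ with defect $D$, its sign chosen so that $\psi(\zeta)\ge0$. The elements $\widetilde T_\gamma$ with $\gamma$ nonseparating are all conjugate, so $\psi$ takes a single value $\alpha$ on them.

To bound $\alpha$ we run one commutator relation on many disjoint subsurfaces at once, as in [Ko2]. Put $m=\lfloor g/3\rfloor$, and choose $m$ disjoint subsurfaces of $F\setminus\{*\}$, each of genus three with one boundary component. Let $T$ be the product of one nonseparating twist in each. Since mapping classes with disjoint supports commute, $T$ is a product of two commutators. So $\widetilde T=\zeta^bC$, where $C$ is a product of two commutators. By (3.2) and (3.3), $|b|=|\phi(\widetilde T)-\phi(C)|\le6N$. Applying $\psi$ gives
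$$m|\alpha|\le6N\psi(\zeta)+3D .$$

By Lemma 2.2 and Proposition 4.1, in $\widetilde\Gamma_*$ we have
$$\zeta^{N\chi}=\Big(\prod_{j=1}^h[\widetilde A_j,\widetilde B_j]\Big)\widetilde T_s^{-1}\cdots\widetilde T_1^{-1},$$
and $\sum\psi(\widetilde T_j)=n\alpha$. There are $h+s$ factors on the right, of which $h$ are commutators. Hence
$$N\chi\,\psi(\zeta)\le(2h+s-1)D+n|\alpha|\le(\chi+1)D+\epsilon\chi\,(6N\psi(\zeta)+3D).$$
Since $1/\chi\le\epsilon$, this gives
$$(1-6\epsilon)N\psi(\zeta)\le(1+4\epsilon)D .$$
The case $D=0$ shows that every homomorphism to $\mathbb R$ vanishes on $\zeta$, so a power of $\zeta$ lies in the commutator subgroup. By Bavard duality, some $\zeta^k$ with $k>0$ is a product of $h'$ commutators, where
$$\frac{h'}k\le\frac{1+5\epsilon}{2N(1-6\epsilon)} .$$
The image of this relation in $\Gamma_*$ defines a surface bundle with a section over a surface of genus $h'$. By Lemma 2.2,
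$$18\sigma=6\kappa=k\ \ge\ \frac{1-6\epsilon}{1+5\epsilon}\,20(g-1)h'\ >\ \frac{1-6\epsilon}{1+5\epsilon}\,5e .$$
As $\sigma\ne0$, Theorem 3.5 shows that $h'\ge2$. Now let $\epsilon\to0$.\done

It remains to prescribe the genera. If two fibrations over the same base have sections of opposite squares, we can remove tubular neighborhoods of the sections and glue along the boundaries. Under this {\it section sum} the fiber genera add. The signatures also add, by Novikov additivity.

\stm{Lemma 4.4} {\it For every $\eta>0$ there is a surface bundle $W$ over the surface $\Sigma_2$ of genus two, with a section of square zero, whose fiber genus $G$ and signature satisfy $\sigma(W)>(\frac{10}9-\eta)G$.}

\pf Let $Y\to B$ be a bundle from Proposition 4.3, with fiber genus $g_1$, base genus $k+1$, and a section of square $x$. We use two results from Baykur, Korkmaz and Monden [BKM]. First, $|x|\le2k$. Second, on a compact surface of genus at least two with any positive number of boundary components, the $j$-th power of the twist about one boundary component is a product of $k+1$ commutators whenever $|j|\le2k$.

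Applied to a surface of genus two with two boundary components, the second result gives a genus two bundle over $B$ with disjoint sections of squares $-x$ and $0$. Its signature is zero, as for every genus two bundle. Its section sum with $Y$ is a bundle $Y'\to B$ with fiber genus $g_1+2$, signature $\sigma(Y)$, and a section of square zero.

Regard $B$ as a cyclic unramified cover of $\Sigma_2$ of degree $k$. Let $\mathbb Z/k$ act on $S^2$ by rotations, and form the sphere bundle $(B\times S^2)/(\mathbb Z/k)$ over $\Sigma_2$. It has signature zero. A pole of $S^2$ gives a section of square zero, and a point on the equator gives a disjoint embedded copy of $B$ with trivial normal bundle. Remove neighborhoods of this copy of $B$ and of the section of $Y'$, and glue by a map covering the identity of $B$.

The result $W$ fibers over $\Sigma_2$ and has a section of square zero. Its fiber is the connected sum of a sphere with $k$ fibers of $Y'$, so $G=k(g_1+2)$. By Novikov additivity $\sigma(W)=\sigma(Y)$. Since $e(Y)=4k(g_1-1)$,
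$$\frac{\sigma(W)}G=4\cdot\frac{g_1-1}{g_1+2}\cdot\frac{\sigma(Y)}{e(Y)},$$
and this can be made arbitrarily close to $10/9$.\done

We now finish the proofs of Theorems 1 and 2.

\pf Fix $h\ge2$ and $\eta>0$. Pull the bundle $W$ of Lemma 4.4 back by an unramified cover $\Sigma_h\to\Sigma_2$. This gives a bundle $W_h$ with signature $(h-1)\sigma(W)$ and a section of square zero. For large $g$ put $a=\lfloor(g-3)/G\rfloor$, so that $aG/(g-1)\to1$ as $g\to\infty$.

Sum $a$ copies of $W_h$ with the product bundle of fiber genus $g-aG$, along disjoint constant sections of the latter. We obtain a genus $g$ bundle over $\Sigma_h$ with
$$\frac\sigma e=\frac{a\,\sigma(W)}{4(g-1)}\ \longrightarrow\ \frac{\sigma(W)}{4G}>\frac5{18}-\frac\eta4 .$$
Since $\eta$ is arbitrary, Theorem 2 follows.

The relation of Korkmaz and Ozbagci, with $h-2$ trivial commutators added, defines a genus three Lefschetz fibration $L\to\Sigma_h$. It has one singular fiber, which is irreducible, and a section of square zero. Reverse the orientation of the base of $W_h$. Sum $a$ copies of the reversed bundle and one copy of $L$ with the product bundle of fiber genus $g-3-aG$. The result is a relatively minimal genus $g$ Lefschetz fibration $M\to\Sigma_h$ with one singular fiber, and
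$$c_1^2(M)=8(g-1)(h-1)+2+3\sigma(L)-3a(h-1)\sigma(W).$$
As $g\to\infty$, the ratio $c_1^2(M)/((g-1)(h-1))$ tends to $8-3\sigma(W)/G$, which is less than $\frac{14}3+3\eta$. This proves Theorem 1.\done

Finally, let $\mathcal H_g$ be the Hodge bundle on $\overline{\mathcal M}_g$. For a relatively minimal Lefschetz fibration with $s$ singular fibers, Mumford's relation gives $12\langle c_1(\mathcal H_g),[\Sigma]\rangle=\kappa+s$. So Theorem 1 improves the coefficient $1/2$ in Li's estimate [Li, \S4] to its best possible value.

\stm{Corollary 4.5} {\it A relatively minimal Lefschetz fibration with $g\ge2$, $h\ge1$ and $s$ singular fibers satisfies
$$\langle c_1(\mathcal H_g),[\Sigma]\rangle\ \ge\ \frac s{12}-\frac5{18}(g-1)(h-1).$$}

The constants $14/3$ and $5/18$ are optimal among constants independent of $g$. We do not determine the best constants for a fixed $g\ge3$. The bundles of Proposition 4.3 need not be holomorphic, so we also leave open whether Kodaira fibrations can approach the slope $17/6$.

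\section*{References}
\begingroup\small\setlength{\parindent}{0pt}

[ACG] E. Arbarello, M. Cornalba and P. Griffiths, Geometry of algebraic curves, Vol. II, Springer, 2011.

[Ba] C. Bavard, Longueur stable des commutateurs, Enseign. Math. 37 (1991) 109--150.

[BG] J. Barge and \'E. Ghys, Cocycles d'Euler et de Maslov, Math. Ann. 294 (1992) 235--265.

[BKM] R. \.I. Baykur, M. Korkmaz and N. Monden, Sections of surface bundles and Lefschetz fibrations, Trans. AMS 365 (2013) 5999--6016.

[CM] D. Chen and M. M\"oller, Quadratic differentials in low genus: exceptional and non-varying strata, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014) 309--369.

[CR] F. Catanese and S. Rollenske, Double Kodaira fibrations, J. Reine Angew. Math. 628 (2009) 205--233.

[EKZ] A. Eskin, M. Kontsevich and A. Zorich, Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow, Publ. Math. IH\'ES 120 (2014) 207--333.

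[GJ] E. Gutkin and C. Judge, Affine mappings of translation surfaces: geometry and arithmetic, Duke Math. J. 103 (2000) 191--213.

[GM] F. Gardiner and H. Masur, Extremal length geometry of Teichm\"uller space, Complex Variables Theory Appl. 16 (1991) 209--237.

[H] U. Hamenst\"adt, Signature of surface bundles and bounded cohomology, arXiv:2011.05792.

[HK] J. Hubbard and S. Koch, An analytic construction of the Deligne--Mumford compactification of the moduli space of curves, J. Differential Geom. 98 (2014) 261--313.

[HM] J. Hubbard and H. Masur, Quadratic differentials and foliations, Acta Math. 142 (1979) 221--274.

[HY] P. T. Ho and S.-K. Yeung, The slope of Kodaira fibrations, arXiv:2612.28609.

[I] N. V. Ivanov, Subgroups of Teichm\"uller modular groups, Transl. Math. Monographs 115, AMS, 1992.

[KMS] S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard flows and quadratic differentials, Ann. of Math. 124 (1986) 293--311.

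[KO] M. Korkmaz and B. Ozbagci, Minimal number of singular fibers in a Lefschetz fibration, Proc. AMS 129 (2001) 1545--1549.

[Ko1] D. Kotschick, Signatures, monopoles and mapping class groups, Math. Res. Lett. 5 (1998) 227--234.

[Ko2] D. Kotschick, Stable length in stable groups, Adv. Stud. Pure Math. 52 (2008) 401--413.

[KZ] D. Korotkin and P. Zograf, Tau function and the Prym class, arXiv:1302.0577.

[Li] T.-J. Li, Symplectic Parshin--Arakelov inequality, Internat. Math. Res. Notices (2000) 941--954.

[Lin] Y. Lin, Chern slope of Kodaira fibrations, arXiv:2612.14898.

[M1] Y. Matsumoto, Diffeomorphism types of elliptic surfaces, Topology 25 (1986) 549--563.

[M2] Y. Matsumoto, Lefschetz fibrations of genus two: a topological approach, in Topology and Teichm\"uller spaces, World Scientific (1996) 123--148.

[Mi] J. Milnor, On the existence of a connection with curvature zero, Comment. Math. Helv. 32 (1958) 215--223.

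[R] M. Rees, An alternative approach to the ergodic theory of measured foliations on surfaces, Ergodic Theory Dynam. Systems 1 (1981) 461--488.

[Sm] I. Smith, Lefschetz fibrations and the Hodge bundle, Geom. Topol. 3 (1999) 211--233.

[Ve] W. Veech, The Teichm\"uller geodesic flow, Ann. of Math. 124 (1986) 441--530.

[Vo] P. Vojta, Diophantine inequalities and Arakelov theory, appendix to S. Lang, Introduction to Arakelov theory, Springer, 1988.

[Wo] J. Wood, Bundles with totally disconnected structure group, Comment. Math. Helv. 46 (1971) 257--273.

\endgroup
\end{document}
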